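\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\begin{document}
\title{Enhancement of the Localisation Length of\\ Two Hard-Core Quantum Walkers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

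\begin{abstract}
We study two quantum walkers on $\Z$ that move in the same static random environment and cannot occupy the same site. The coins have uniformly distributed phases and a small reflection probability $1/\ell$, so that a single walker is localised on the scale $\ell$. We show that the pair spreads at least diffusively, up to a logarithm, for a time $\ell^{1+c}$, and that it remains spread out at all later times. Consequently the localisation lengths of the pair and of one walker satisfy $\cL_2\geq \cL_1^{1+\gamma}$ for large $\ell$, where $\gamma>0$ is an absolute constant. This proves, for a deterministic contact interaction, the power law enhancement predicted by Shepelyansky and Imry, though not their quadratic law.
\end{abstract}

\section{Introduction}

Whether an interaction can help two particles to travel along a disordered chain has been debated for more than thirty years. Dorokhov \cite{Do} found such an effect for a pair bound by an attractive potential. Shepelyansky \cite{Sh} and Imry \cite{Im} then argued that a mere contact interaction, even a repulsive one, lets a pair spread over a length $\cL_2\sim\cL_1^2$ when the one particle localisation length $\cL_1$ is large. The existence of the effect was contested in \cite{RS}, and the random matrix assumptions behind the prediction were criticised in \cite{PS}. Later studies have supported laws ranging from a logarithmic gain \cite{KKF} to the quadratic one \cite{Fr}; see \cite{TAEF} for large scale simulations and more references. The mathematical literature on several particles is concerned with proving localisation, for instance at strong disorder or weak interaction \cite{CS,AW}. We know of no proof that a short range interaction yields $\cL_2/\cL_1\to\infty$ in any one dimensional model with i.i.d.\ disorder.

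Quantum walks are a convenient setting for this question. A walker on $\Z$ carries a direction of motion, which is updated by a site dependent unitary matrix, the coin, before each step. Random coins lead to dynamical localisation \cite{JM,ASW}. When their phases are uniformly distributed and their reflection probability $1/\ell$ is small, all eigenfunctions decay on the same length, close to $2\ell$ \cite{VFQF}. For two such walkers with a contact phase shift, the simulations of \cite{MVFF} indicate that the width of a wave packet saturates at $\cL_2\sim\cL_1^{1.2}$.

Our aim is to prove a power law enhancement for two walkers with a {\em hard core}: whenever a step would bring them to the same site, they both bounce back. This interaction is deterministic, translation invariant and independent of $\ell$, and both walkers see the same i.i.d.\ coins.

We obtain two lower bounds. Theorem \ref{thm:diff} shows that at times $\ell\leq T\leq\ell^{1+c}$ the centre of mass is spread over at least $\sqrt{\ell T/\ln\ell}$ sites, while the walkers stay within a distance of order $\ell\ln\ell$ of each other. Theorem \ref{thm:main} shows that the spreading is not undone later, and gives
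\[
\cL_1\lesssim\ell\ln\ell,\qquad \cL_2\geq\tfrac12\,\ell^{1+2\gamma},
\]
for absolute constants $c,\gamma>0$. Here the localisation length is the long time width of a wave packet. Our exponent $\gamma$ is small. The quadratic law remains open, as do the cases of the Anderson--Hubbard Hamiltonian and of the phase shift of \cite{MVFF}.

In Section \ref{sec:net} a gauge transformation turns the hard core into independent uniform phases attached to the collisions, so that the motion becomes a succession of excursions between collisions. We bound the law of one excursion from below by the method of Asch and Joye \cite{AJ}, which consists in averaging over uniform phases and keeping only the paths determined by the oriented edges they visit. Section \ref{sec:self} shows that the excursions are self-averaging, by means of an approximate symmetry. Section \ref{sec:diff} shows that interference between different sequences of collisions is negligible, and Section \ref{sec:loc} deals with long times.

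\section{Hard-Core Random Quantum Walks}

Throughout, $0<r<1$, $t=\sqrt{1-r^2}$, and $\ell=r^{-2}$ is larger than some absolute constant. We write $a\lesssim b$ if $a/b$ is bounded above by an absolute constant. Inner products are antilinear in the first argument.

\subsection{One walker}

The Hilbert space is $l_2(\Z\times\{+,-\})$, with basis $|x,\sigma\ket$. The walk is $U=\Sigma C$, where $\Sigma|x,\sigma\ket=|x+\sigma,\sigma\ket$ and $C$ acts at the site $x$ by
\begin{equation}\label{coin}
C_x=\begin{pmatrix}\alpha_{x,+}&0\\0&\alpha_{x,-}\end{pmatrix}
\begin{pmatrix}t&r\\-r&t\end{pmatrix}
\begin{pmatrix}\beta_{x,+}&0\\0&\beta_{x,-}\end{pmatrix}.
\end{equation}
The $\alpha_{x,\sigma}$ and $\beta_{x,\sigma}$ are independent and uniform on the unit circle.

\subsection{Two walkers}

Let $\cH$ be spanned by the vectors $|x_1,\sigma_1;x_2,\sigma_2\ket$ with $x_2-x_1$ even, and let $\Pi$ be the projection onto $x_2-x_1\geq2$. The centre of mass is $X=(x_1+x_2)/2$. Two free walkers evolve by $W=U\otimes U$. Put
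\[
f_x=|x,+;x,-\ket,\qquad o_x=|x-1,-;x+1,+\ket ,
\]
and define isometries $F,O:l_2(\Z)\to\cH$ by $Fe_x=f_x$ and $Oe_x=o_x$, where $(e_x)$ is the canonical basis. A free step can leave the range of $\Pi$ only by arriving at some $f_x$, and can enter it only by arriving at some $o_x$. More precisely, with $\Pi^\perp=1-\Pi$ and $\Omega=\Pi W\Pi$,
\begin{equation}\label{inout}
\Pi^\perp W\Pi=FF^*W,\qquad \Pi W\Pi^\perp=OO^*W,\qquad \Omega\Omega^*=\Pi-OO^* .
\end{equation}

\begin{definition}
The hard-core walk is the unitary operator $V=\Omega+OF^*W$ on the range of $\Pi$.
\end{definition}

Thus the coins are applied as usual and the walkers then move, unless both aim at the same site. In that case they stay where they are and reverse their directions.

\begin{rems}
i) Walkers at odd distance never aim at the same site, whence the restriction to even distances.\\
ii) The hard core is not the Pauli principle, since two free fermions with opposite directions may share a site.
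\end{rems}

\subsection{Localisation Length}

For an evolution $\mathcal U$, an initial state $\psi$, a set $B$ of configurations and $T>1$, the averaged probability of $B$ on the time scale $T$ is
\begin{equation}\label{abel}
P_T(B)=\frac1T\sum_{n\geq0}\Big(1-\frac1T\Big)^n\,\E\|\one_B\,\mathcal U^n\psi\|^2 .
\end{equation}
We write $P_T^{1}$ when $\mathcal U=U$ and $\psi=|0,+\ket$, and simply $P_T$ when $\mathcal U=V$ and $\psi=o_0$.

\begin{definition}
The localisation length $\cL_1$ is the limit inferior, as $T\to\infty$, of the mean of $|x|$ under $P^1_T$. The localisation length $\cL_2\in[0,\infty]$ is that of the mean of $\max(|x_1|,|x_2|)$ under $P_T$.
\end{definition}

These are first moment versions of the saturation widths used in \cite{MVFF}. We need one particle localisation with an explicit dependence on $\ell$. The argument is of a standard kind and is given in the Appendix.

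\begin{lem}\label{lem:one}
For all $T>1$ and $y\geq1$, and for either initial direction,
\[
P^1_T(|x|\geq y)\lesssim \ell\, e^{-y/(5\ell)} .
\]
In particular $\cL_1\lesssim\ell\ln\ell$.
\end{lem}

The same bound applies to each member of a free pair.

\section{From Collisions to a Random Network}\label{sec:net}

\subsection{Collision phases}

\begin{lem}\label{lem:gauge}
The probabilities $P_T$ are unchanged if one takes
\begin{equation}\label{gauged}
C_x=\begin{pmatrix}t&r\xi_x\\-r\bar\xi_x&t\end{pmatrix},\qquad
V=\Omega+ODF^*W,\qquad De_x=d_xe_x,
\end{equation}
where all the $\xi_x$ and $d_x$ are independent and uniform on the unit circle.
\end{lem}

\begin{proof}
Let $\Lambda$ multiply $|x,\sigma\ket$ by a phase $\lambda(x,\sigma)$. Conjugation by $\Lambda\otimes\Lambda$ does not affect position probabilities. It preserves the form $\Omega+ODF^*W$, with
\begin{equation}\label{gaugerule}
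(C_x)_{\sigma\sigma'}\mapsto\frac{\lambda(x+\sigma,\sigma)}{\lambda(x,\sigma')}(C_x)_{\sigma\sigma'},\qquad
d_x\mapsto\frac{\lambda(x-1,-)\,\lambda(x+1,+)}{\lambda(x,+)\,\lambda(x,-)}\,d_x .
\end{equation}
Start from (\ref{coin}) and $D=1$. First take $\lambda(\cdot,-)=1$, and let the $\lambda(x,+)$ be i.i.d.\ uniform and independent of the coins. For each fixed $\Lambda$ the new coins have the law (\ref{coin}), so they are independent of $\Lambda$. The new phases $d_x=\lambda(x+1,+)/\lambda(x,+)$ are i.i.d.\ uniform.

Next choose $\lambda$ recursively, as a function of the diagonal entries of the coins, so that these entries become $t$. The coins then have the form (\ref{gauged}). The $\xi_x$ are i.i.d.\ uniform, because $\alpha_{x,+}\beta_{x,-}$ is uniform and independent of the diagonal entries. Given the coins, the $d_x$ are multiplied by fixed phases, so they remain i.i.d.\ uniform.
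\end{proof}

From now on we use (\ref{gauged}) unless otherwise stated.

\subsection{Excursions}

Until the end of Section \ref{sec:diff} we assume
\[
\ell\leq T\leq\ell^{1.01},\qquad z=(1-1/T)^{1/2},
\]
and we set
\[
G=(1-z\Omega)^{-1}\Pi,\qquad \Psi=GO,\qquad S=zF^*W\Psi,\qquad A=T^{-1/2}\Psi,\qquad \Psi_x=\Psi e_x .
\]
These operators depend on $\xi$ but not on $D$. The vector $\Psi_x$ is the wave emitted by a collision at $x$, and $S_{yx}$ is the amplitude for the next collision to occur at $y$. By (\ref{inout}),
\begin{equation}\label{wave}
(1-zW)\Psi=O-FS .
\end{equation}

A random operator is called covariant if translating the environment conjugates it by translations. For covariant $B$ defined on $l_2(\Z)$ put $\tn{B}^2=\E\|Be_0\|^2$. On $l_2(\Z)$ stationarity gives $\tn{B}=\tn{B^*}$. Applying this to $(B^*B)^{1/2}B'$, we get
\begin{equation}\label{trace}
\tn{BB'}\leq\tn{B}\,\sup\|B'\|
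\end{equation}
for covariant $B'$ acting in $l_2(\Z)$. Let $\Pi_j$ be the projection onto $x_2-x_1=j$.

\begin{lem}\label{lem:basic}
We have $S^*S+A^*A=1$, $\|S\|\leq z$, and
\begin{equation}\label{network}
P_T(B)=\E\|\one_BA(1-DS)^{-1}e_0\|^2 .
\end{equation}
Moreover, for all $y$, all $j$ and all basis vectors $b$,
\begin{equation}\label{kac}
\E\,S_{y0}^2=0,\qquad \E\|Gb\|^2\leq T,\qquad \tn{\Pi_j\Psi}\leq2 .
\end{equation}
\end{lem}

\begin{proof}
The two terms in $\Psi u=Ou+z\Omega\Psi u$ are orthogonal. Hence $\|\Psi u\|^2=\|u\|^2+z^2\|\Psi u\|^2-\|Su\|^2$. This gives the first identity, and also $\|S\|\leq z$ since $\|\Psi u\|\geq\|u\|$.

Now take $\lambda(x,\sigma)=e^{i\theta\sigma x/2}$ and put $\xi^\theta_x=e^{i\theta x}\xi_x$, so that $\xi^\theta$ has the law of $\xi$. Conjugation by $\Lambda\otimes\Lambda$ maps $W(\xi)$, $\Omega(\xi)$ and $V(\xi,D)$ to $e^{i\theta}$ times $W(\xi^\theta)$, $\Omega(\xi^\theta)$ and $V(\xi^\theta,e^{i\theta}D)$. The laws of the moduli of the resolvent entries therefore do not depend on the argument of the spectral parameter. Parseval's identity in this argument gives, for basis vectors $b,b'$ and $\mathcal U\in\{W,\Omega,V\}$,
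\begin{equation}\label{pars}
\E|\bra b',(1-z\,\mathcal U)^{-1}b\ket|^2=\sum_{n\geq0}z^{2n}\,\E|\bra b',\mathcal U^nb\ket|^2 .
\end{equation}
Since $(1-zV)\Psi=O(1-DS)$, we obtain (\ref{network}), as well as $\E\|Gb\|^2\leq T$.

The operator $\Lambda\otimes\Lambda$ fixes $f_x$ and multiplies $o_x$ by $e^{i\theta}$. Hence, for complex $|\zeta|<1$,
\begin{equation}\label{rot}
S(e^{i\theta}\zeta,\xi^\theta)=e^{-i\theta}S(\zeta,\xi).
\end{equation}
So the holomorphic function $\E\,S_{y0}(\zeta)^2$ is multiplied by $e^{-2i\theta}$ under a rotation by $\theta$, and all its Taylor coefficients vanish.

Finally, $\sum_n\|O^*\Omega^{*n}b\|^2\leq1$, because the sum telescopes by (\ref{inout}). By stationarity and (\ref{pars}), $\tn{\Pi_j\Psi}^2$ is the sum of $\sum_nz^{2n}\E\|O^*\Omega^{*n}b\|^2$ over the four basis vectors $b$ with $X=0$ and $x_2-x_1=j$.
\end{proof}

\subsection{Lower Bounds from Single Paths}

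The mean step distribution and the mean loss per excursion are
\[
\mu(y)=\E|S_{y0}|^2,\qquad \kappa=\E\|Ae_0\|^2=1-\sum_y\mu(y).
\]

\begin{lem}\label{lem:mu}
We have $\mu(y)\gtrsim1/\ell$ for $1\leq y\leq\ell$, and
\begin{equation}\label{loss}
\frac{\ell}{T}\lesssim\kappa\lesssim\frac{\ell\ln\ell}{T},\qquad
\tn{\one_{x_2-x_1>y}A}^2\lesssim\ell\,e^{-y/(10\ell)}\quad(y\geq0).
\end{equation}
\end{lem}

\begin{proof}
By (\ref{rot}), $\mu(y)=\sum_{n\geq1}z^{2n}\E|\bra f_y,W\Omega^{n-1}o_0\ket|^2$. These moduli are gauge invariant, so we may compute them with the coins (\ref{coin}). The amplitude is a sum over pairs of paths, and a step from $x$ in the direction $\sigma$ carries the factor $\alpha_{x,\sigma}$. As in \cite{AJ}, the average over $\alpha$ is a sum of squares, one for each multiset of oriented edges. We keep some multisets that come from a single pair of paths.

For $j\geq0$, let the first walker go from $-1$ down to $-1-j$ and then up to $y$. Let the second go from $1$ up to $y+1+j$ and then down to $y$. Both take $n=y+1+2j$ steps, and their distance is at least $2$ before time $n$.

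No other pair has the same multiset. Indeed, the edges $1\to0$ and $0\to-1$ do not occur in it. So the first walker must use every oriented edge of $[-1-j,-1]$ exactly once before leaving this interval, which forces its first $2j$ steps. Its remaining $y+1$ steps must lead to the right. The edges left for the second walker then form a single path.

This pair contains two reflections, so it contributes $z^{2n}r^4t^{4n-4}$. The sum over $0\leq j\leq\ell$ is $\gtrsim1/\ell$.

The component of $\Omega^no_0$ in which the walkers never turn has modulus $t^{2n}$. Thus $T\kappa\geq\sum_nz^{2n}t^{4n}\gtrsim\ell$.

By (\ref{wave}), $\Psi=(1-zW)^{-1}(O-FS)$. To reach a distance larger than $y$ from $o_0$ or $f_0$, one of two free walkers must move by at least $y/2-1$. So (\ref{trace}), (\ref{pars}) and Lemma \ref{lem:one} give the last bound in (\ref{loss}). By (\ref{kac}), distances up to $y$ contribute at most $2y/T$ to $\kappa$. The choice $y=40\,\ell\ln\ell$ gives the upper bound on $\kappa$.
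\end{proof}

\section{Self-Averaging of the Excursions}\label{sec:self}

Let $v=(Se_0,Ae_0)$, a unit vector in $l_2(\Z)\oplus\cH$. The purpose of this section is the following estimate.

\begin{prop}\label{prop:self}
For every deterministic operator $B$ with $\|B\|\leq1$,
\[
\operatorname{Var}\bra v,Bv\ket\lesssim\ell^{-1/4},\qquad\text{and}\qquad\E\sum_y|S_{y0}|^4\lesssim\ell^{-1/4}.
\]
\end{prop}

We shall bound the gradient of $v$ with respect to the phases $\xi_w$. The phase $\xi_w$ acts on the two lines $x_1=w$ and $x_2=w$, so we first estimate the mass that a wave can put on one line.

\subsection{Waves on lines}

Let $T_0=2^K$ be the power of two in $(\ell^{0.99}/2,\ell^{0.99}]$, and put $\delta=r\ln\ell$. Note that $K\delta\sqrt{T_0}\to0$ as $\ell\to\infty$. Let $\tilde U=\Sigma\tilde C$, where $\tilde C_x=C_x$ for $|x|\leq3\ell^2$ and $\tilde C_x=1$ otherwise.

The next lemma is a simple unitary analogue of the propagator bounds of Black, Drogin and Hern\'andez \cite{BDH1}. We use the following inequality \cite[Theorem 1.5]{Tr}. If the $N_x$ are fixed $p\times p$ matrices with $\sum N_xN_x^*\leq n$ and $\sum N_x^*N_x\leq n$, and the $\varepsilon_x$ are independent fair signs, then $\|\sum\varepsilon_xN_x\|\geq s$ has probability at most $2p\,e^{-s^2/(2n)}$.

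\begin{lem}\label{lem:good}
There is an event $\cG$ of probability at least $1-\ell^{-10}$ on which
$\|\tilde U^n-\Sigma^n\|\leq2\delta\sqrt n$ for $n=1,2,4,\dots,T_0$.
\end{lem}

\begin{proof}
Put $E_n=\sum_{k<n}\Sigma^{-k}(\tilde C-1)\Sigma^k$. The diagonal part of the coins contributes at most $n(1-t)\leq r\sqrt n$ to $\|E_n\|$. The rest is $r(N-N^*)$, where
\[
N=\sum_{|x|\leq3\ell^2}\xi_xN_x,\qquad N_x=\sum_{k<n}|x-k,+\ket\bra x+k,-| .
\]
Condition on the $\xi_x$ up to their signs, and apply the inequality above with $s=\frac14\sqrt n\ln\ell$ and $p\lesssim\ell^2$. With probability at least $1-\ell^{-10}$ we get $\|E_n\|\leq\delta\sqrt n$ for all the stated $n$. This defines $\cG$.

Let $Y_n=\Sigma^{-n}\tilde U^n$ and $a_n=\|Y_n-1-E_n\|$. Then $a_1=0$. From $Y_{2n}=(\Sigma^{-n}Y_n\Sigma^n)Y_n$ we get
\[
a_{2n}\leq2a_n+(\delta\sqrt n+a_n)^2 .
\]
By induction, $a_n\leq2j\delta^2n\leq\delta\sqrt n$ for $n=2^j\leq T_0$.
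\end{proof}

Call $\Phi\in\cH$ {\em admissible} if $\|\Phi\|\leq5\sqrt T$ and
\[
(1-W)\Phi=Ou_1+Fu_2+WFu_3+\Phi',\qquad \|u_i\|\leq1,\quad\|\Phi'\|\leq5T^{-1/2}.
\]
By (\ref{wave}) and $1-z\leq1/T$, the vector $\Psi u$ is admissible whenever $\|u\|\leq1$. Let $J_w$ be the projection onto the line $x_1=w$, and put $b=\sqrt{T/T_0}$.

\begin{lem}\label{lem:line}
On $\cG$, every admissible $\Phi$ satisfies $\|J_w\Phi\|\lesssim b$ for $|w|\leq2\ell^2$. The same holds for the lines $x_2=w$.
\end{lem}

\begin{proof}
We transfer a smoothing estimate from the reflectionless evolution by a dyadic decomposition, in the spirit of \cite{KT}. Let $W_1,W_0$ be unitaries with $\|W_1^{2^j}-W_0^{2^j}\|\leq4\delta2^{j/2}$ for $j<K$. Let $J$ be a projection with $JW_0^nJ=0$ for all $n\geq1$, so that $\|J\sum_{n<p}W_0^n\|\leq\sqrt p$. For $0\leq j\leq k\leq K$ put
\[
H_j=\sum_{n<2^j}W_0^n\sum_{p<2^{k-j}}W_1^{p2^j}.
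\]
For $j<k$ we have
\[
H_j-H_{j+1}=\sum_{n<2^j}W_0^n\,\big(W_1^{2^j}-W_0^{2^j}\big)\sum_{p<2^{k-j-1}}W_1^{p2^{j+1}} .
\]
Therefore $\|JH_0\|\leq2^{k/2}+2k\delta2^k\leq2\cdot2^{k/2}$. With $\cM_k(W_1)=2^{-k}\sum_{n<2^k}W_1^n$, this reads
\begin{equation}\label{smooth}
\|\cM_k(W_1)J\|=\|J\cM_k(W_1)\|\leq2\cdot2^{-k/2}.
\end{equation}
The equality holds because $\cM_k(W_1)^*=\cM_k(W_1)W_1^{1-2^k}$.

On $\cG$, we may apply (\ref{smooth}) to $(W_1,W_0)=(\tilde U\otimes U,\Sigma\otimes U)$ with $J=J_w$. We may also apply it to $(\tilde U\otimes\tilde U,\Sigma\otimes\Sigma)$ with $J=OO^*$ or $J=FF^*$.

Write $\cM_k=\cM_k(W)$, and recall that walkers move by one site per step. For $|w|\leq2\ell^2$ we thus have $J_w\cM_k=J_w\cM_k(\tilde U\otimes U)$. Moreover, only the sources $o_x,f_x$ with $|x-w|\leq2T_0+2$ are seen by $J_w\cM_k^2$ or $J_w\cM_k^2W$, and $\cM_k$ acts on them as $\cM_k(\tilde U\otimes\tilde U)$. It follows that
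\[
\|J_w\cM_k\|\lesssim2^{-k/2},\qquad
\|J_w\cM_k^2O\|+\|J_w\cM_k^2F\|+\|J_w\cM_k^2WF\|\lesssim2^{-k}.
\]
Now $\cM_0=1$ and $\cM_k-\cM_{k+1}=2^{k-1}\cM_k^2(1-W)$, so that
\[
\Phi=\cM_K\Phi+\sum_{k<K}2^{k-1}\cM_k^2(1-W)\Phi .
\]
Hence $\|J_w\Phi\|\lesssim\sqrt{T/T_0}+K+\sqrt{T_0/T}\lesssim b$. The lines $x_2=w$ are treated in the same way.
\end{proof}

\subsection{An approximate symmetry}

Letting one walker advance by two steps while the other waits amounts, approximately, to moving the site of the last collision by one. Put $U_1=U\otimes1$ and $U_2=1\otimes U$.

\begin{lem}\label{lem:sym}
For all $k\geq1$,
\[
\E\|U_1^{2k}\Psi_0-\Psi_{-k}\|^2+\E\|U_2^{2k}\Psi_0-\Psi_k\|^2\lesssim k^2r^2T .
\]
\end{lem}

\begin{proof}
The unitary $Y=U\otimes U^{-1}$ commutes with $W$. Let $Y_0$ and $W_0$ be the values of $Y$ and $W$ at $r=0$. Since $\|C-1\|\leq\sqrt2\,r$, both $\|Y-Y_0\|$ and $\|W-W_0\|$ are at most $3r$. One checks on basis vectors that, with $\tau e_x=e_{x-1}$,
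\[
Y_0O=O\tau,\qquad \Pi Y_0F=0,\qquad \Pi^\perp Y\Pi=\Pi^\perp Y\Pi_2,\qquad O^*W_0\Pi^\perp Y_0\Pi_2=0 .
\]
Apply $\Pi Y$ to (\ref{wave}), use (\ref{inout}), and then apply $G$. This gives
\[
Y\Psi-\Psi\tau=G(Y-Y_0)O-G(Y-Y_0)FS+z\Psi\,\big(O^*W\Pi^\perp Y\Pi_2\big)\,\Pi_2\Psi+\Pi^\perp Y\Pi_2\Psi .
\]
Each of $(Y-Y_0)o_0$ and $(Y-Y_0)f_0$ is a combination of four fixed basis vectors, with coefficients bounded by $3r$. By (\ref{kac}) and (\ref{trace}), the first two terms have $\tn{\cdot}\lesssim r\sqrt T$. The same holds for the third, since $\|\Psi\|\leq\sqrt T$, the bracket has norm at most $6r$, and $\tn{\Pi_2\Psi}\leq2$. The fourth has $\tn{\cdot}\leq2\leq2r\sqrt T$.

Finally, $\|(1-W)\Psi_x\|\leq3\leq3r\sqrt T$, while $U_1^2=YW$ and $U_2^2=Y^{-1}W$. This proves the case $k=1$. The general case follows from unitarity and stationarity.
\end{proof}

\subsection{Proof of Proposition \ref{prop:self}}

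Let $\partial_w$ be the derivative with respect to the argument of $\xi_w$, and put
\[
\epsilon^2=\sup_{\|u\|^2+\|\phi\|^2\leq1}\ \sum_w|\bra(u,\phi),\partial_wv\ket|^2 .
\]
We claim that
\begin{equation}\label{grad}
\E\,\epsilon^2\lesssim\ell^{-1/4}.
\end{equation}
This is enough. Indeed, Wirtinger's inequality on the circle and the Efron--Stein inequality give $\operatorname{Var}h\leq\E\sum_w|\partial_wh|^2$. Hence $\operatorname{Var}\bra v,Bv\ket\leq4\E\epsilon^2$. Since $\E S_{y0}^2=0$, they also give $\E|S_{y0}|^4\leq4\E(|S_{y0}|^2\epsilon^2)$, which we sum over $y$.

\medskip
\noindent{\bf The adjoint wave.} Fix $(u,\phi)$. We may assume $\phi=\Pi\phi$. Define
\[
\Phi=Fu+G^*\big(zW^*Fu+T^{-1/2}\phi\big).
\]
We have $\|G\|\leq2T$. Also $\|G^*W^*F\|\leq\sqrt T$, because in $G^*W^*F=W^*F+z\Omega^*G^*W^*F$ the two terms have orthogonal ranges. So $\|\Phi\|\leq4\sqrt T$. Furthermore $O^*\Phi=S^*u+A^*\phi$ has norm at most one, and (\ref{inout}) gives
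\begin{equation}\label{adj}
(1-zW^*)\Phi=T^{-1/2}\phi+Fu-zW^*OO^*\Phi .
\end{equation}
Multiplying by $W$ shows that $\Phi$ is admissible.

The last two terms of (\ref{adj}) lie in the range of $\Pi^\perp$. Differentiating (\ref{wave}) and pairing with $\Phi$, we therefore get
\[
\bra(u,\phi),\partial_wv\ket=z\bra\Phi,(\partial_wW)\Psi_0\ket,\qquad \partial_wW=\partial_wU\otimes U+U\otimes\partial_wU .
\]
We treat the first term of $\partial_wW$. The second is treated in the same way, with the roles of the walkers exchanged and $\Psi_{-k}$ in place of $\Psi_k$.

For $\Theta\in\cH$, let $\Theta(w,\sigma)$ be the state of the second walker obtained by fixing $(x_1,\sigma_1)=(w,\sigma)$. Put
\[
Z=\Sigma\otimes U,\qquad \hat\Phi=Z^*\Phi,\qquad \Gamma_\sigma[\Theta,\Theta'](w)=\bra\Theta(w,\sigma),\Theta'(w,-\sigma)\ket .
\]
Since $\partial_wC=ir(\xi_w|w,+\ket\bra w,-|+\bar\xi_w|w,-\ket\bra w,+|)$, we have
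\begin{equation}\label{gamma}
|\bra\Phi,(\partial_wU\otimes U)\Psi_0\ket|\leq r\sum_{\sigma=\pm}|\Gamma_\sigma[\hat\Phi,\Psi_0](w)| .
\end{equation}
The Cauchy--Schwarz inequality gives $\epsilon^2\lesssim r^2T^2$ in all cases, so the complement of $\cG$ is negligible in (\ref{grad}). The lines $|w|>\ell^2$ contribute $\lesssim T^3z^{2\ell^2-2}$, which is negligible too. We now work on $\cG$, and $\|\cdot\|_*$ denotes the $l_2$ norm over $|w|\leq\ell^2$.

\medskip
\noindent{\bf Moving the source.} The definition of $Z$ gives the identity
\[
\Gamma_\sigma[Z^{-k}\Theta,Z^k\Theta'](w)=\Gamma_\sigma[\Theta,U_2^{2k}\Theta'](w+k\sigma).
\]
Consequently,
\begin{align*}
\Gamma_\sigma[\hat\Phi,\Psi_0]={}&\Gamma_\sigma[\hat\Phi-Z^{-k}\hat\Phi,\Psi_0]+\Gamma_\sigma[Z^{-k}\hat\Phi,\Psi_0-Z^k\Psi_0]\\
&+\Gamma_\sigma[\hat\Phi,U_2^{2k}\Psi_0-\Psi_k](\cdot+k\sigma)+\Gamma_\sigma[\hat\Phi,\Psi_k](\cdot+k\sigma).
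\end{align*}
Let $1\leq k\leq m=\lceil\ell^{1/3}\rceil$. Admissibility and $\|Z-W\|\lesssim r$ show that $\|\hat\Phi-Z^{-k}\hat\Phi\|$ and $\|\Psi_0-Z^k\Psi_0\|$ are $\lesssim mr\sqrt T$. In each of the first three terms, one argument has norm $\lesssim b$ on every line involved, by Lemma \ref{lem:line}. With $\eta_k=\|U_2^{2k}\Psi_0-\Psi_k\|$, we obtain
\begin{equation}\label{moved}
\|\Gamma_\sigma[\hat\Phi,\Psi_0]\|_*^2\lesssim b^2\big(m^2r^2T+\eta_k^2\big)+\sum_{|w|\leq2\ell^2}|\Gamma_\sigma[\hat\Phi,\Psi_k](w)|^2 .
\end{equation}
Lemma \ref{lem:line} also gives $\|J_w\Psi\|\lesssim b$. Applying this to the adjoint operator yields
\[
\sum_{k}|\Gamma_\sigma[\hat\Phi,\Psi_k](w)|^2\lesssim b^2\|\hat\Phi(w,\sigma)\|^2 .
\]
So the average of the last term of (\ref{moved}) over $1\leq k\leq m$ is $\lesssim b^2T/m$. The resulting bound does not depend on $(u,\phi)$. By (\ref{gamma}) and Lemma \ref{lem:sym},
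\[
\E\,\epsilon^2\lesssim b^2r^2T\Big(m^2r^2+\frac1m\Big)+\ell^{-1}\lesssim\ell^{0.02+0.01-1/3},
\]
which implies (\ref{grad}). \qed

\section{Lower Bound on the Spreading of the Pair}\label{sec:diff}

\subsection{Elimination of the collision sites}

We next show that the network (\ref{network}) behaves like a classical Markov chain when the columns of $S$ are spread out. Averaging over one phase $d_y$ performs a star--mesh (Kron) reduction \cite{DB} of the probabilities $|S_{yx}|^2$, and we carry out these reductions in random order. Random elimination controlled by martingales was used for graph Laplacians by Kyng and Sachdeva \cite{KS}. Control of fluctuations by fourth moments of resolvent rows appears in \cite{BDH2}, and is combined with random orders and Schur complements, in a far more elaborate scheme, in \cite{OAI}. The following elementary version suffices here.

\begin{lem}\label{lem:elim}
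There is an absolute constant $a\geq1$ with the following property. Let $I$ be a set of $N$ points and $\mathcal K$ a Hilbert space. Let $S$ on $l_2(I)$ and $A:l_2(I)\to\mathcal K$ be fixed operators with $\|S\|\leq\rho<1$ and $S^*S+A^*A\leq1$. Let $D$ be diagonal with i.i.d.\ uniform phases, and let $0<s<1$ with $sN$ an integer.

Then, on an enlarged probability space, there are a $\sigma$-algebra $\cF$ and an $\cF$-measurable point $x$, uniform on $I$ and independent of $D$, such that $\psi=\E\big(A(1-DS)^{-1}e_x\,|\,\cF\big)$ satisfies
\begin{equation}\label{elim}
\E\,|\bra\psi,\chi\psi\ket-h(x)|\lesssim\frac{s}{(1-\rho)^2}+s^{-a}\Big(\frac RN+\sqrt{\frac QN}\Big)^{1/2}
\end{equation}
for every $h:I\to\C$ with $|h|\leq1$ and every operator $\chi$ on $\mathcal K$ with $\|\chi\|\leq1$. Here
\[
Q=\sum_{i,j}|S_{ji}|^4,\qquad R=\sum_i|H_{ii}|^2,\qquad H=S^*hS+A^*\chi A-h .
\]
\end{lem}

\begin{proof}
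Order $I$ uniformly at random, independently of $D$, and let $x$ be the last point. We remove the first $(1-s)N$ points one at a time.

\medskip
\noindent{\bf One step.} Denote the current objects again by $S,A,H,Q,R$, and let $m$ be the current number of points. The next point $y$ is uniform among them. If $|S_{yy}|\leq1/2$, reveal $d_y$ and put $g=d_y/(1-d_yS_{yy})$. Otherwise discard $y$ without revealing $d_y$, and put $g=0$. In both cases $|g|\leq2$, and $g$ has conditional mean zero.

For $u$ vanishing at $y$, put $\tilde u=u+g(Su)_ye_y$. Define $A'u=A\tilde u$, and let $S'u$ be the restriction of $S\tilde u$ to the remaining points. Thus $S'_{ji}=S_{ji}+gS_{jy}S_{yi}$. We have $\tilde u_y=d_y(S\tilde u)_y$ in the first case and $\tilde u_y=0$ in the second. Hence $S'^*S'+A'^*A'\leq1$. It follows that at every step $\|H\|\leq2$, and that the matrix $p_{ji}=|S_{ji}|^2$ has row and column sums at most one. In particular $\|p\|\leq1$ and $Q\leq m$.

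Expanding the fourth power and averaging over $d_y$, we get
\[
\E_{d_y}|S'_{ji}|^4-p_{ji}^2\lesssim p_{ji}p_{jy}p_{yi}+p_{jy}^2p_{yi}^2 .
\]
The sum of the right hand side over $i,j,y$ is at most $\|p\|_{HS}\|p^2\|_{HS}+Q\leq2Q$. So, conditionally on the past,
\begin{equation}\label{Qstep}
\E\,Q'-Q\lesssim Q/m .
\end{equation}

If $d_y$ is revealed, then $|\tilde u_y|=|(S\tilde u)_y|$ gives $H'_{ii}=\bra\tilde e_i,H\tilde e_i\ket$, where $\tilde e_i=e_i+gS_{yi}e_y$. Therefore
\[
\E_{d_y}|H'_{ii}|^2-|H_{ii}|^2\lesssim p_{yi}|H_{ii}||H_{yy}|+p_{yi}\big(|H_{iy}|^2+|H_{yi}|^2\big)+p_{yi}^2 .
\]
Sum over $i$ and $y$. The first term gives at most $R$. The others give $\lesssim\sqrt{mQ}$, by the Cauchy--Schwarz inequality, $\sum|H_{iy}|^4\leq16m$ and $Q\leq m$.

If $y$ is discarded, then $H'_{ii}=H_{ii}-h(y)p_{yi}$, so $R'\leq R+5$. At most $16Q$ of the current points would be discarded if chosen. Altogether,
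\begin{equation}\label{Rstep}
\E\,R'-R\lesssim\big(R+\sqrt{NQ}\big)/m .
\end{equation}

\medskip
\noindent{\bf Conclusion.} We return to the original meaning of $S,A,Q,R$ and mark the final objects with a hat. Let $\hat I$ be the set of the $sN$ remaining points. The sum of $1/m$ over all steps is at most $\ln(1/s)$. So (\ref{Qstep}) and (\ref{Rstep}) give an absolute constant $a_0$ such that
\[
\E\,\hat Q\leq s^{-a_0}Q,\qquad \E\,\hat R\lesssim s^{-a_0}\big(R+\sqrt{NQ}\big).
\]

Let $\cF$ be generated by the order and the revealed phases. Let $\hat D$ be obtained from $D$ by setting the other phases to zero. By construction, $\hat Ae_x=A(1-\hat DS)^{-1}e_x$, and $\hat Se_x$ is the restriction of $S(1-\hat DS)^{-1}e_x$ to $\hat I$. Given $\cF$, the unrevealed phases are i.i.d.\ uniform, so any monomial containing one of them has conditional mean zero. The Neumann series then shows that
\[
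\E\big((1-DS)^{-1}\,|\,\cF\big)=(1-\hat DS)^{-1}.
\]
In particular $\psi=\hat Ae_x$, and the definition of $\hat H$ gives
\[
|\bra\psi,\chi\psi\ket-h(x)|\leq|\hat H_{xx}|+|\hat S_{xx}|^2+\sum_{j\in\hat I\setminus\{x\}}|\hat S_{jx}|^2 .
\]
Given the elimination, $x$ is uniform on $\hat I$. The first two terms therefore have means at most $(\E\hat R/(sN))^{1/2}$ and $(\E\hat Q/(sN))^{1/2}$.

By Jensen's inequality, the mean of the last term does not decrease if $\hat S$ is replaced by $S(1-DS)^{-1}$. The pair $(\hat I,x)$ is independent of $D$, and given $x$ any other point lies in $\hat I$ with probability at most $s$. So this mean is at most $s(1-\rho)^{-2}$. Since $Q\leq N$, we obtain (\ref{elim}).
\end{proof}

\subsection{Diffusion beyond the one particle length}

\begin{thm}\label{thm:diff}
There is an absolute constant $c>0$ such that, for all large $\ell$, all $\ell\leq T\leq\ell^{1+c}$ and all $L\geq\ell$, the hard-core walk satisfies
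\begin{equation}\label{diff}
P_T(|X|\leq L)\lesssim L\sqrt{\frac{\ln\ell}{\ell T}}+\ell^{-c},
\qquad P_T(x_2-x_1>50\,\ell\ln\ell)\lesssim\ell^{-1}.
\end{equation}
\end{thm}

\begin{rem}
On these time scales the walkers thus travel as a pair, with a diffusion constant at least of order $\ell/\ln\ell$. Nothing attracts them to each other. They keep meeting because each of them alone is localised.
\end{rem}

\begin{proof}
Take $c=1/(100a)$, with $a$ as in Lemma \ref{lem:elim}. The second bound follows from (\ref{network}), (\ref{trace}), (\ref{loss}) and $\|(1-DS)^{-1}\|\leq2T$.

For the first, put $\rho=1-\ell^{-2c}$ and $s=1/\lceil\ell^{5c}\rceil$. Let $N$ be a multiple of $1/s$, and set
\[
I=\{1,\dots,N\},\qquad S_I=\rho\,\one_IS\one_I,\qquad A_I=A\one_I .
\]
Fix $\xi$ and $x\in I$, and expand $(1-DS)^{-1}e_x$ in monomials of the $d_y$. These monomials are orthonormal, and replacing $S$ by $S_I$ multiplies each of them by a number in $[0,1]$. Therefore
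\[
\E_D\|\one_{|X-x|>L}A(1-DS)^{-1}e_x\|^2\geq\E_D\|\one_{|X-x|>L}A_I(1-DS_I)^{-1}e_x\|^2 .
\]
Apply Lemma \ref{lem:elim} to $S_I$ and $A_I$, for each fixed $\xi$. By (\ref{network}), stationarity and Jensen's inequality,
\begin{equation}\label{far}
P_T(|X|>L)\geq\E\|\psi\|^2-\E\|\one_{|X-x|\leq L}\psi\|^2 .
\end{equation}

For real $q$ define
\[
\hat\mu(q)=\sum_y\mu(y)e^{iqy},\qquad h_q=\frac{\E\bra Ae_0,e^{iqX}Ae_0\ket}{1-\rho^2\hat\mu(q)} .
\]
The numerator has modulus at most $\kappa$. The real part of the denominator is at least $\kappa+\rho^2\sum_y\mu(y)(1-\cos qy)$. Thus $|h_q|\leq1$, and Lemma \ref{lem:mu} gives
\begin{equation}\label{hq}
|h_q|\lesssim\frac{\kappa}{\kappa+q^2\ell^2}\quad(|q|\leq1/\ell),\qquad 1-h_0\leq\frac{1-\rho^2}{\kappa}\lesssim\ell^{-c}.
\end{equation}

We use (\ref{elim}) with $h(y)=h_qe^{iqy}$ and $\chi=e^{iqX}$. By the choice of $h_q$, the variable $\bra v,(\rho^2h\oplus\chi)v\ket-h_q$ has mean zero. The entry $e^{-iqi'}H_{i'i'}$, for $i'\in I$, is a translate of this variable, up to an error bounded by $\sum_{y\notin I}|S_{yi'}|^2\leq1$. The mean of this error, averaged over $i'\in I$, tends to zero as $N\to\infty$, since $\mu$ is summable. Proposition \ref{prop:self} now gives
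\[
\E\,R/N\lesssim\ell^{-1/4}\ \text{ for large }N,\qquad \E\,Q/N\lesssim\ell^{-1/4},
\]
uniformly in $q$. Hence
\begin{equation}\label{char}
\E\,|\bra\psi,e^{iq(X-x)}\psi\ket-h_q|\lesssim\ell^{-c}+\ell^{5ac-1/16}\lesssim\ell^{-c}.
\end{equation}
At $q=0$ this gives $1-\E\|\psi\|^2\lesssim\ell^{-c}$.

The probability density $\nu(q)=L(1-L|q|)_+$ has a non-negative Fourier transform, which exceeds $1/2$ on $[-L,L]$. So (\ref{char}) and (\ref{hq}) give
\[
\E\|\one_{|X-x|\leq L}\psi\|^2\leq2\int\E|\bra\psi,e^{iq(X-x)}\psi\ket|\,\nu(q)\,dq\lesssim\frac{L\sqrt\kappa}{\ell}+\ell^{-c}.
\]
Inserting this in (\ref{far}) and using $\kappa\lesssim\ell\ln\ell/T$, we obtain (\ref{diff}).
\end{proof}

\section{Localisation Length of the Pair}\label{sec:loc}

It remains to exclude that the wave packet contracts at later times.

\begin{thm}\label{thm:main}
Let $c$ be as in Theorem \ref{thm:diff} and $\gamma=c/20$. For all large $\ell$ and all $T\geq\ell^{1+c}$,
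\begin{equation}\label{late}
P_T\big(\max(|x_1|,|x_2|)\leq\ell^{1+2\gamma}\big)\lesssim\ell^{-\gamma}.
\end{equation}
Consequently, for all large $\ell$,
\[
\cL_2\geq\tfrac12\,\ell^{1+2\gamma}\geq\cL_1^{1+\gamma}.
\]
\end{thm}

\begin{rems}
i) Let $B$ be the finite set of configurations in (\ref{late}). Letting $T\to\infty$ and using Wiener's theorem, we get $\E\sum_\omega\|\one_B\,p_\omega o_0\|^2\lesssim\ell^{-\gamma}$, where the $p_\omega$ are the eigenprojections of $V$. So the eigenfunctions that overlap $o_0$ have, on average, almost none of their weight within distance $\ell^{1+2\gamma}$ of the origin.\\
ii) If a bound $P_T(\max|x_i|>y)\leq\ell^{p}e^{-y/\xi}$ holds for all $T$ and $y$, with $p\geq1$, then $\xi\gtrsim\ell^{1+2\gamma}/(p\ln\ell)$. This should be compared with Lemma \ref{lem:one}. We make no claim on decay rates with an unrestricted prefactor, nor on the finiteness of $\cL_2$.
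\end{rems}

\begin{proof}
Put $T_*=\ell^{1+c}$, $L=\lfloor\ell^{1+2\gamma}\rfloor$ and $m=\lceil\ell^{1-2\gamma}\rceil$. Theorem \ref{thm:diff} gives
\[
\pi_*:=P_{T_*}(|X|\leq3L)\lesssim\ell^{-6\gamma}.
\]
Define
\[
\cA_T(B)=\frac1T\sum_{n\geq0}\Big(1-\frac1T\Big)^nV^nBV^{-n},\qquad
\varrho=\sum_{|x|\leq L}|o_x\ket\bra o_x|,\qquad \varsigma=\frac1m\sum_{n<m}V^n\varrho V^{-n}.
\]
The idea is that the Hilbert--Schmidt norm of $\cA_T(B)$ can only decrease with $T$. We apply this to a truncation of $\varsigma$.

The vector $V^no_x$ has overlap of modulus $t^{2n}$ with $|x-1-n,-;x+1+n,+\ket$, and these basis vectors are all distinct. Let $\varsigma_0$ be $1/m$ times the projection onto those with $|x|\leq L$ and $n<m$. Then $\|\varsigma-\varsigma_0\|_1\lesssim L\sqrt{m/\ell}$.

Let $J$ be the spectral projection of $\varsigma$ onto $(2/m,\infty)$, and put $\varsigma'=(1-J)\varsigma$. We have $\tr J\varsigma_0\leq\operatorname{rank}J/m\leq\frac12\tr J\varsigma$. Hence
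\begin{equation}\label{trunc}
\tr(\varsigma-\varsigma')\leq2\|\varsigma-\varsigma_0\|_1\lesssim L\ell^{-\gamma}.
\end{equation}
Moreover $0\leq\varsigma'\leq\varsigma$ and $\varsigma'\leq\frac2m\one_{|X|\leq2L}$.

Conjugation by $V$ is unitary on Hilbert--Schmidt operators. On its spectral value $e^{i\theta}$, the map $\cA_T$ is a multiplier of squared modulus $(1+4T(T-1)\sin^2(\theta/2))^{-1}$, which decreases with $T$. The numbers $c_n=\tr(\varsigma'V^n\varsigma'V^{-n})$ are non-negative and even in $n$. So, for $T\geq T_*$,
\begin{align*}
\|\cA_T\varsigma'\|_{HS}^2&\leq\|\cA_{T_*}\varsigma'\|_{HS}^2=\frac1{2T_*-1}\sum_{n\in\Z}\Big(1-\frac1{T_*}\Big)^{|n|}c_n\\
&\leq2\tr\big(\varsigma'\cA_{T_*}\varsigma'\big)\leq\frac8m\tr\big(\one_{|X|\leq2L}\,\cA_{T_*}\varrho\big).
\end{align*}
The last step uses $\cA_{T_*}\varsigma\leq(1-1/T_*)^{-m}\cA_{T_*}\varrho\leq2\cA_{T_*}\varrho$. By stationarity,
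\begin{equation}\label{purity}
\E\|\cA_T\varsigma'\|_{HS}^2\lesssim L\pi_*/m\lesssim\ell^{-2\gamma}.
\end{equation}

Let $\chi$ be the projection onto $|x_1|,|x_2|\leq2L$, so that $\|\chi\|_{HS}\lesssim L$. Dropping fewer than $m$ initial terms in $\cA_T$ shows that $\tr\chi\cA_T\varrho\leq(2L+1)m/T+\tr\chi\cA_T\varsigma$. By stationarity again,
\begin{align*}
(2L+1)\,P_T\big(\max(|x_1|,|x_2|)\leq L\big)&\leq\E\tr\chi\cA_T\varrho\\
&\leq(2L+1)\frac mT+\E\tr(\varsigma-\varsigma')+\|\chi\|_{HS}\,\E\|\cA_T\varsigma'\|_{HS}.
\end{align*}
By (\ref{trunc}) and (\ref{purity}), the right hand side is $\lesssim L\ell^{-\gamma}$. This proves (\ref{late}). The bound on $\cL_2$ follows, and the comparison with $\cL_1$ is a consequence of Lemma \ref{lem:one}.
\end{proof}

\section{Appendix}

\noindent{\bf Proof of Lemma \ref{lem:one}:}\\
We use the coins (\ref{coin}). Let $e=|0,\sigma_0\ket$, $|\zeta|^2=1-1/T$ and $\psi=(1-\zeta U)^{-1}e$.

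Fix $x\geq1$, and let $\psi_>$ and $U_>$ be the restrictions of $\psi$ and $U$ to the sites larger than $x$. Then
\[
\psi_>=\psi(x+1,+)\,(1-\zeta U_>)^{-1}|x+1,+\ket,\qquad \psi(x,-)=\zeta\bra x,-|U\psi_>\ket .
\]
So $\psi(x,-)=a_x\psi(x+1,+)$, where $a_x$ depends only on the coins at sites larger than $x$. Unitarity of $U$ gives $|\psi(x+1,+)|^2-|\psi(x,-)|^2=(1-|\zeta|^2)\|\psi_>\|^2$, whence $|a_x|\leq1$.

The equation at $(x+1,+)$ now yields
\[
|\psi(x+1,+)|\leq\frac{t}{|1-\zeta a_x(C_x)_{+-}|}\,|\psi(x,+)| .
\]
Let $m_k$ be the product of these factors over $1\leq x<k$. Given the coins to the right of $x$, the phase of $(C_x)_{+-}$ is uniform. The conditional mean of the factor at $x$ is therefore at most
\[
t\sum_{j\geq0}16^{-j}\binom{2j}{j}^2r^{2j}\leq t\Big(1+\frac{r^2}{4t^2}\Big)\leq e^{-r^2/5}.
\]
Integrating over $C_1,C_2,\dots$ in this order, we get $\E\,m_k\leq e^{-(k-1)/(5\ell)}$.

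Since $|\psi(k,+)|\leq m_k\|\psi\|$ and $|\psi(k,-)|\leq m_{k+1}\|\psi\|$,
\[
\|\one_{x\geq y}\psi\|^2\leq\|\psi\|^2\min\Big(1,2\sum_{k\geq y}m_k^2\Big)\leq2\|\psi\|^2\sum_{k\geq y}m_k .
\]
The $m_k$ do not depend on $C_0$. On the other hand, $T^{-1}\|\psi\|^2=2\operatorname{Re}\bra e,\psi\ket-1$. Its mean over $\beta_{0,\sigma_0}$ equals one, because $\bra e,\psi\ket$ is a power series in this phase with constant term one. Hence
\[
T^{-1}\E\|\one_{x\geq y}\psi\|^2\lesssim\ell\,e^{-y/(5\ell)} .
\]
The left half-line is treated in the same way. Averaging over the argument of $\zeta$ and using Parseval's identity gives the bound on $P_T^1$. Summing its minimum with $1$ over $y$ gives $\cL_1\lesssim\ell\ln\ell$. \qed

\end{document}
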